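\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=0.9in]{geometry}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\newtheorem*{definition}{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\G}{\Gamma}
\newcommand{\g}{\gamma}
\newcommand{\f}{\mathbf{f}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\DC}{\mathrm{DC}}
\newcommand{\Diff}{\mathrm{Diff}^\infty_\omega(M)}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\step}[2]{\smallskip\noindent{\bf Step #1: #2}}

\title{Finite orbits of uniformly expanding groups of surface diffeomorphisms}
\author{Claude}
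\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how many finite orbits a group of smooth area-preserving diffeomorphisms of a closed surface can have. Suppose that the group is generated by a uniformly expanding random walk and contains a twisting element, such as an integrable twist or a map with a nondegenerate elliptic periodic point. We show that it has only finitely many finite orbits, unless it is smoothly conjugate to a group of rational affine maps of the torus. This is a smooth counterpart of a theorem of Cantat and Dujardin on algebraic surfaces. In the smooth setting only countability was known. When there is a nondegenerate elliptic point, our bound is stable under perturbation, and an open and dense set of such systems is minimal and has a unique stationary measure.
\end{abstract}

\section{Introduction}

A single area-preserving map of a surface often has infinitely many periodic orbits. For a large group of such maps, finite orbits should be rare, since their points have to be periodic for all elements at once. There is one familiar exception. Under the group generated by
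$$\begin{pmatrix}1&1\\0&1\end{pmatrix}\quad\text{and}\quad\begin{pmatrix}1&0\\1&1\end{pmatrix},$$
every rational point of $\T^2=\R^2/\Z^2$ has a finite orbit.

This example fits a general expectation: in a system with measure rigidity, infinitely many special orbit closures should force an algebraic structure. Theorems of this kind are known for totally geodesic submanifolds \cite{BFMS,FFL} and for orbit closures of translation surfaces \cite{EFW}. See Filip's survey \cite{Fi} for the outlook beyond homogeneous dynamics.

For finite orbits on surfaces, the known results are algebraic. Cantat and Dujardin \cite{CD} considered non-elementary automorphism groups of projective surfaces over a number field which contain a parabolic element. They proved that if the finite orbits are Zariski dense, then the group is a Kummer group, meaning that it comes from affine maps of a complex torus. Corvaja, Tsimerman and Zannier \cite{CTZ} treated surfaces with two elliptic fibrations by counting rational points. Both proofs use heights, which are not available for diffeomorphisms.

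In the smooth setting, measure rigidity holds under the condition of \emph{uniform expansion}. By work of Brown and Rodriguez Hertz \cite{BR}, Liu and Xu, and Chung \cite{Ch}, every ergodic stationary measure of a uniformly expanding area-preserving walk is either the area or finitely supported. Chung also showed that every orbit is finite or dense, and that there are at most countably many finite orbits. B\'enard and Zhang \cite{BZ} have since obtained stronger equidistribution statements for the infinite orbits. These results leave open whether a non-affine system can have infinitely many finite orbits.

In this paper we answer this question for groups that contain a twisting element. This hypothesis takes the place of the parabolic element in \cite{CD}.

\subsection{Main results}

Let $M$ be a closed connected oriented surface with a smooth area form $\omega$ of total area $1$, and let $m$ be the associated measure. Fix a Riemannian metric with area form $\omega$, an integer $k\ge2$, and positive weights $p_1,\dots,p_k$ with sum $1$. To a tuple $\f=(f_1,\dots,f_k)\in\Diff^k$ we associate the group $\G$ that it generates and the measure $\mu=\sum p_i\delta_{f_i}$. We write $w_n$ for the composition of $n$ independent maps of law $\mu$, and $\E$ for the expectation.

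\begin{definition}
The tuple $\f$ is \emph{uniformly expanding} if there are $N\geq1$ and $C_0>0$ such that $\E\log|Dw_N(v)|\ge C_0$ for every unit tangent vector $v$.
\end{definition}

\begin{definition}
A map $g\in\Diff$ is \emph{twisting} if one of the following holds.
\begin{enumerate}[label=(T\arabic*)]
\item It has a \emph{nondegenerate elliptic} periodic point: the multipliers have modulus $1$ and are not roots of unity of order at most $4$, and the first Birkhoff invariant is nonzero.
\item On some embedded annulus, a power of $g$ has the form $(\theta,r)\mapsto(\theta+r,r)$ in smooth coordinates, where $\theta\in\T=\R/\Z$ and $r$ ranges over an interval.
\end{enumerate}
\end{definition}

\begin{theoremA}
Suppose that $\f$ is uniformly expanding and $\G$ contains a twisting element. Then exactly one of the following holds.
\begin{enumerate}[label=(\alph*)]
\item $\G$ has finitely many finite orbits.
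\item There is a $C^\infty$ diffeomorphism $M\to\T^2$ that conjugates $\G$ to a subgroup of $\SL(2,\Z)\ltimes(\Q/\Z)^2$.
\end{enumerate}
\end{theoremA}

In particular (a) always holds on the sphere and in higher genus. Let $\mathcal E\subset\Diff^k$ be the open set of uniformly expanding tuples whose group contains an element of type (T1).

\begin{theoremB}
Every $\f\in\mathcal E$ has a neighborhood on which the number of points with finite orbit is bounded by a constant.
\end{theoremB}

\begin{theoremC}
The tuples without finite orbits form an open and dense subset of $\mathcal E$. For each of them, $m$ is the only stationary probability measure, and the random walk started at any point of $M$ equidistributes in Ces\`aro average. In particular every orbit is dense.
\end{theoremC}

The openness in Theorem C does not follow from a Baire argument. Orbits of any fixed size are easy to destroy, but arbitrarily small perturbations might create very large ones. Theorem B rules this out.

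\subsection{The twisting condition}

Condition (T2) holds for the matrices above. It also holds for the time-one map of any Hamiltonian flow that has an annulus of closed orbits with nonconstant period. Condition (T1) is open and depends only on a finite jet at one periodic point. Every nonempty open subset of $\Diff$ contains the support of a finitely supported uniformly expanding measure \cite{Po,ES}. Hence $\mathcal E$ is nonempty on every surface, for suitable $k$ and weights.

Our method needs a twisting element. It does not apply, for instance, to groups all of whose nontrivial elements are Anosov, and for such groups the question remains open.

\subsection{Outline of the proof}

A finite orbit avoids the KAM circles of a twisting element $g$, so it passes through the resonance gaps between them. There it contains almost exact arithmetic progressions, and the rotation number of $g$ is almost exactly rational. We evaluate the rotation number of one conjugate of $g$ along a progression of another. This produces many rational points very close to a smooth curve. The determinant method of Bombieri and Pila \cite{BP} then gives a differential equation of order four.

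Large finite orbits equidistribute, so the equation holds on sets of positive area, for all pairs of conjugates. It forces $\G$ to preserve a measurable connection, and uniform expansion makes this connection Lipschitz and flat. Passing through an invariant connection is a familiar step in the rigidity of Anosov systems, see \cite{BL}.

The sections are organized as follows.
\begin{itemize}
\item Section \ref{equi} shows that large finite orbits equidistribute (Proposition \ref{equidist}).
\item Section \ref{reg} proves a regularity statement for measurable tensors (Proposition \ref{regularity}).
\item Section \ref{kam} describes the dynamics in the gaps between KAM circles.
\item Section \ref{ident} derives the differential equation (Proposition \ref{identity}).
\item Section \ref{conn} constructs the invariant connection (Proposition \ref{connection}).
\item Section \ref{affine} produces the affine structure and proves Theorems A, B and C.
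\end{itemize}
From now on $\f$ is uniformly expanding. The letters $C,c$ denote positive constants that may change from line to line.

\section{Equidistribution of finite orbits}\label{equi}

We use the following classification, which rests on \cite{BR}.

\begin{theorem}[{\cite[Thm.~C]{Ch}}]\label{rigidity}
Every ergodic $\mu$-stationary probability measure on $M$ is either finitely supported or equal to $m$.
\end{theorem}

For a finite set $Y\subset M$, let $\nu_Y$ be the uniform probability measure on $Y$.

\begin{proposition}\label{equidist}
\begin{enumerate}[label=(\alph*)]
\item There is a neighborhood of $\f$ on which, for each $s$, the number of orbits with at most $s$ points is bounded.
\item The measure $m$ is $\G$-ergodic.
\item Let $\f_n\to\f$, and let $O_n$ be a finite orbit of the group generated by $\f_n$, with $|O_n|\to\infty$. Then $\nu_{O_n}\to m$.
\end{enumerate}
\end{proposition}

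The proof uses the Margulis function of \cite[Lem.~4.3, Prop.~4.6]{Ch}. We give it because we need uniformity in the tuple.

\begin{lemma}\label{moment}
There is $\delta\in(0,1)$ such that $\E|Dw_n(v)|^{-\delta}\le Ce^{-cn}$ for all $n\geq 0$ and all unit vectors $v$.
\end{lemma}

\begin{proof}
Let $L$ bound $\big|\log|Dw_N(v)|\big|$. Since $e^{-t}\le1-t+t^2$ for $|t|\le1$, we have $\E|Dw_N(v)|^{-\delta}\le1-\delta C_0+\delta^2L^2<1$ for small $\delta$. Iterate, using independence.
\end{proof}

\begin{proof}[Proof of Proposition \ref{equidist}]
Put $u(x,y)=\dist(x,y)^{-\delta}$, and choose $n$ so that the bound in Lemma \ref{moment} is at most $1/4$. Use Taylor's formula for nearby points and the Lipschitz bound on $w_n^{-1}$ for the others. This gives $B$ such that
$$\E\,u(w_nx,w_ny)\le\tfrac12u(x,y)+B\qquad(x\ne y),$$
for all tuples in a neighborhood of $\f$. If $Y$ is a finite invariant set for such a tuple, then $w_n$ permutes the pairs of distinct points of $Y$. Summing over these pairs, we obtain
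\begin{equation}\label{energy}
\sum_{x\ne y\in Y}u(x,y)\le2B|Y|^2.
\end{equation}
Take for $Y$ the union of two orbits with at most $s$ points each. Then \eqref{energy} bounds the distance between them from below, which proves (a).

In particular $\G$ has countably many finite orbits. By Theorem \ref{rigidity}, almost every ergodic component of a nonatomic stationary measure is therefore equal to $m$. So $m$ is ergodic, and it is the only nonatomic stationary measure. This proves (b).

In (c), any limit $\nu$ of the $\nu_{O_n}$ is $\G$-invariant. By \eqref{energy}, it satisfies $(\nu\times\nu)\{\dist<r\}\le2Br^\delta$. Hence $\nu$ has no atoms, and $\nu=m$.
\end{proof}

\section{Regularity of invariant tensors}\label{reg}

Let $S^dT^*M$ be the bundle of homogeneous polynomials of degree $d$ on the tangent planes. For $P\in S^dT_x^*M$, write $\g_*P=P\circ(D_x\g)^{-1}$.

\begin{proposition}\label{regularity}
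Let $d\ge2$, and let $\sigma$ be a measurable section of $S^dT^*M$. Suppose that for every $\g\in\G$,
$$\sigma(\g x)=\g_*\sigma(x)+c_\g(x)\qquad\text{for a.e. }x,$$
where $c_\g$ is smooth. Then $\sigma$ agrees almost everywhere with a Lipschitz section. If all $c_\g$ vanish, then $\sigma=0$ almost everywhere.
\end{proposition}

The reason is that such tensors grow faster than nearby points separate.

\begin{lemma}\label{tensor}
For each $d\ge2$ there is $n$ such that, for all $x\in M$ and all nonzero $P\in S^dT_x^*M$,
$$\E\log\frac{|(w_n)_*P|}{|P|}\ \ge\ \E\log\|D_xw_n\|+2.$$
\end{lemma}

\begin{proof}
Let $u,v\in T_xM$ be orthonormal, and write $A_j=D_xw_j$. Since $\det A_j=1$, the sine of the angle between $A_ju$ and $A_jv$ is $(|A_ju||A_jv|)^{-1}$. The logarithmic expansion of a generator is a Lipschitz function of the direction. Therefore
$$\big|\log|A_nu|-\log|A_nv|\big|\le C\sum_{j<n}\min\{1,(|A_ju||A_jv|)^{-1}\}\le C\sum_{j<n}(|A_ju||A_jv|)^{-\delta/2}.$$
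By Cauchy--Schwarz and Lemma \ref{moment}, the right side has bounded expectation. As $\|A_n\|\le2\max(|A_nu|,|A_nv|)$, it follows that
\begin{equation}\label{topgrowth}
\E\log|A_nv|\ge\E\log\|A_n\|-C.
\end{equation}
The same holds for covectors, which $\omega$ identifies with vectors.

Factor $P=\ell_1\cdots\ell_d$ into complex linear forms. By compactness, the norm of such a product is comparable to the product of the norms, with constants depending only on $d$. Apply \eqref{topgrowth} to the larger of the real and imaginary parts of each $\ell_i$. We get
$$\E\log\frac{|(w_n)_*P|}{|P|}\ge d\,\E\log\|A_n\|-C.$$
Finally, $\E\log\|A_n\|\ge cn-C$ by Lemma \ref{moment} and Jensen's inequality.
\end{proof}

\begin{proof}[Proof of Proposition \ref{regularity}]
Take $n$ from Lemma \ref{tensor}, and write $w=w_n$, which takes finitely many values. Let $M_0$ be an invariant conull set on which the equation for $\sigma$ holds for all $\g$.

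\step{1}{$\sigma$ is bounded.}
Since $\|D_xw\|\ge1$, the argument of Lemma \ref{moment} gives $\eta>0$ such that $\E|w_*P|^{-\eta}\le(1-\eta)|P|^{-\eta}$ for all $P\ne0$. The terms $c_w$ are bounded. So there is $R>0$ such that
$$\E|\sigma(wx)|^{-\eta}<|\sigma(x)|^{-\eta}\qquad\text{whenever }x\in M_0\text{ and }|\sigma(x)|>R.$$
Thus $h=\min(R^{-\eta},|\sigma|^{-\eta})$ satisfies $\E h(wx)\le h(x)$ on $M_0$, with strict inequality where $|\sigma|>R$. The two sides have the same integral against $m$. Hence $|\sigma|\le R$ almost everywhere. If all $c_\g$ vanish, then any $R>0$ works, and $\sigma=0$.

\step{2}{$\sigma$ is Lipschitz.}
Shrink $M_0$ to an invariant conull set on which $|\sigma|\le R$. Let $r_0$ be the injectivity radius. For $x,y\in M_0$ with $\dist(x,y)<r_0$, let $\Delta(x,y)$ be $\sigma(x)$ minus the parallel transport of $\sigma(y)$ to $x$. There is $r_1>0$ such that, if $\dist(x,y)\le r_1$, then
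$$\dist(wx,wy)\le2\|D_xw\|\dist(x,y)<r_0,\qquad|\Delta(wx,wy)-w_*\Delta(x,y)|\le C\dist(x,y).$$
For $\varepsilon>0$, let $Q(x,y)=|\Delta(x,y)|/(\dist(x,y)+\varepsilon)$. Its supremum $Q^*$ is finite. By Lemma \ref{tensor}, some value of $w$ satisfies $|w_*\Delta(x,y)|\ge7\|D_xw\||\Delta(x,y)|$. If $\dist(x,y)\le r_1$, this gives
$$Q^*\ge Q(wx,wy)\ge\tfrac72Q(x,y)-C.$$
For the remaining pairs, $Q\le2R/r_1$. So $Q^*\le\max\{2R/r_1,\frac27(Q^*+C)\}$, and $Q^*$ is bounded independently of $\varepsilon$. Hence $\sigma|_{M_0}$ is Lipschitz, and it extends to $M$.
\end{proof}

\section{KAM charts}\label{kam}

Fix the exponent $\tau=36$. For $0<\kappa\le1/40$, let
$$\DC_\kappa=\{r\in\R:|r-p/q|\ge\kappa q^{-\tau}\text{ for all }p/q\in\Q\}.$$
Fractions are written in lowest terms.

\begin{definition}
Let $J$ be a compact interval with endpoints in $\DC_\kappa$, such that $D=J\cap\DC_\kappa$ has positive measure. A \emph{KAM chart} for $g\in\Diff$, with data $(\kappa,J)$, is a $C^5$ embedding $\Phi:\T\times J\to M$ such that
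$$g(\Phi(\theta,r))=\Phi(\theta+r,r)\qquad\text{for all }\theta\in\T,\ r\in D.$$
We write $K=\Phi(\T\times D)$ and $A=\Phi(\T\times\operatorname{int}J)$. On $A$, let $\rho$ be the coordinate $r$, and let $X$ be the vector field $\Phi_*\partial_\theta$.
\end{definition}

The set $K$ has positive area and contains no periodic point of $g$. If $\g\in\Diff$, then $\g\Phi$ is a KAM chart for $\g g\g^{-1}$. In case (T2), a power of $g$ clearly has a KAM chart. In case (T1), we use the KAM theorem in its Whitney smooth form, due to Lazutkin and P\"oschel \cite{La,Pos}. The version for maps with small twist, which applies to the Birkhoff normal form, is in \cite{Sh}. For $C^\infty$ maps these results allow any Diophantine exponent, and their estimates are locally uniform in the map.

\begin{theorem}[KAM]\label{KAM}
Suppose that $g$ has a nondegenerate elliptic point of period $\ell$. Then there are data $(\kappa,J)$ and a neighborhood $\mathcal U$ of $g$ in $\Diff$ such that $(g')^\ell$ has a KAM chart with these data for every $g'\in\mathcal U$. The charts can be chosen in a compact set of $C^5$ embeddings.
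\end{theorem}

A \emph{gap} is a component $I$ of $J\setminus D$, and $\Phi(\T\times I)$ is its \emph{gap annulus}. Each gap is a union of intervals $\{|r-p/q|<\kappa q^{-\tau}\}$. Choose in it a fraction $p/q$ with least denominator, and call $q$ the \emph{denominator} of the gap. At most $Cq$ gaps have denominator $q$.

\begin{lemma}\label{gap}
A gap with denominator $q$ has length at most $q^{-\tau}$.
\end{lemma}

\begin{proof}
Put $\lambda=\kappa q^{-\tau}$, and suppose that the gap contains $[p/q+\lambda,p/q+2\lambda]$. This interval is then covered by the intervals centered at fractions $p'/q'\neq p/q$ with $q'\ge q$ and $|p'/q'-p/q|\le3\lambda$. Such a fraction satisfies $1\le3\lambda qq'$. So if a denominator $q'$ occurs, it occurs at most $6\lambda q'+1\le9\lambda q'^2$ times. The total length of the cover is at most $18\kappa\lambda\sum q'^{\,2-\tau}<\lambda$, a contradiction. The same holds to the left of $p/q$. Hence the length of the gap is at most $4\lambda$.
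\end{proof}

\begin{lemma}\label{progression}
Every gap annulus is $g$-invariant. If $x=\Phi(\theta_0,r_0)$ lies in a gap annulus with fraction $p/q$, then
$$\dist\big(g^ix,\ \Phi(\theta_0+ip/q,\,r_0)\big)\le Cq^{1-\tau}\qquad(0\le i<q).$$
The constant depends only on $C^1$ bounds for $g$, $\Phi$ and $\Phi^{-1}$.
\end{lemma}

\begin{proof}
The map $g$ preserves the orientation of $M$ and of each boundary circle of the annulus. So it preserves the sides of these circles, and hence the annulus. In the chart, $g$ rotates each boundary circle by $p/q+O(q^{-\tau})$. By Lemma \ref{gap} and the $C^1$ bound, it changes $\theta$ by $p/q+O(q^{-\tau})$ throughout the annulus. Now iterate. The coordinate $r$ stays in the gap.
\end{proof}

\section{A differential identity}\label{ident}

To treat Theorems A and B together, we work under the following hypothesis.
\begin{enumerate}[label=($*$)]
\item There are tuples $\f_n\to\f$, generating groups $\G_n$, and finite $\G_n$-orbits $O_n$ with $|O_n|\to\infty$. Moreover, some word in the generators defines elements $g_n\in\G_n$ and $g\in\G$ which have KAM charts $\Phi_n$ and $\Phi$ with the same data, and $\Phi_n\to\Phi$ in $C^5$.
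\end{enumerate}
The sequences $\f_n$ and $\Phi_n$ are allowed to be constant. For two KAM charts $\Phi_1,\Phi_2$, define functions on $A_1\cap A_2$ by
$$W_{ij}=4(X_i^3\rho_j)^2-3(X_i^2\rho_j)(X_i^4\rho_j),\qquad\mathcal C(\Phi_1,\Phi_2)=(X_1\rho_2)\,W_{12}\,W_{21}.$$

\begin{proposition}\label{identity}
Assume $(*)$. For all $\g_1,\g_2\in\G$, the function $\mathcal C(\g_1\Phi,\g_2\Phi)$ vanishes almost everywhere on $\g_1K\cap\g_2K$.
\end{proposition}

The arithmetic input is the following instance of the determinant method \cite{BP}.

\begin{lemma}\label{det}
Given $L\ge1$, the following situation is impossible for all large integers $q$. A function $F$ on an interval satisfies
$$\|F\|_{C^5}\le L,\qquad|4(F''')^2-3F''F''''|\ge1/L.$$
There are integers $j_1<\dots<j_5\le j_1+L$, with $j_i/q$ in the interval, and fractions $a_i/b_i$ with $b_i\le q$, such that $|F(j_i/q)-a_i/b_i|\le Lq^{-12}$.
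\end{lemma}

\begin{proof}
Put $t_i=(j_i-j_1)/q$. For $y\in\R^5$, let $\Lambda(y)$ be the determinant with rows $(1,t_i,t_i^2,y_i,t_iy_i)$. The Wronskian of $1,t,t^2,F,tF$ is $2(4(F''')^2-3F''F'''')$. Taking divided differences, we find for $y_i=F(j_i/q)$ that
$$\Lambda(y)=\prod_{i<l}(t_l-t_i)\cdot\Big(\frac{(4(F''')^2-3F''F'''')(j_1/q)}{144}+O(q^{-1})\Big).$$
Thus $|\Lambda(y)|$ is comparable to $q^{-10}$, with constants depending only on $L$.

Replacing $y_i$ by $y_i'=a_i/b_i$ changes the determinant by $O(q^{-12})$. So $0<|\Lambda(y')|\le Cq^{-10}$ for large $q$. On the other hand, $q^4b_1\cdots b_5\Lambda(y')$ is an integer, so $|\Lambda(y')|\ge q^{-9}$. This is a contradiction for large $q$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{identity}]
Write $\g_i$ as a word, and let $\g_{i,n}$ be its value at $\f_n$. Then $\Phi_{i,n}=\g_{i,n}\Phi_n$ is a KAM chart for an element $g_{i,n}\in\G_n$, and it converges in $C^5$ to $\g_i\Phi$.

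Suppose that the conclusion fails. Then there is an interior point $z$ of both annuli at which $\mathcal C\ne0$, and every neighborhood of $z$ meets $\g_1K\cap\g_2K$ in positive area. The circles of the two charts are transverse at $z$, so $X_2\rho_1(z)\ne0$ as well. Choose small coordinate rectangles $R_1,R_2\subset\T\times\operatorname{int}J$ around the preimages of $z$. For large $n$, the four functions
$$|X_1\rho_2|,\quad|X_2\rho_1|,\quad|W_{12}|,\quad|W_{21}|,$$
computed with the charts $\Phi_{1,n},\Phi_{2,n}$, are bounded away from zero on both sets $\Phi_{i,n}(R_i)$, uniformly in $n$. Choose an open set $U\ni z$ such that a fixed neighborhood of $\overline U$ lies in both of these sets for large $n$. Put
$$\beta=m(U\cap\g_1K\cap\g_2K)>0.$$
These conditions are symmetric in the two charts.

\step{1}{Many points have large denominators.}
Each $x\in O_n\cap U$ is periodic for $g_{i,n}$, so it lies in a gap annulus of $\Phi_{i,n}$. Let $q_i(x)$ be the denominator of this gap.

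Fix $T$, and remove from $U$ the finitely many closed gap annuli of the two limit charts with denominator less than $T$. The remaining open set has area at least $\beta$. For large $n$, any given compact subset of it misses the corresponding annuli of $\Phi_{1,n}$ and $\Phi_{2,n}$. By Proposition \ref{equidist}(c),
$$\liminf_n\nu_{O_n}\{x\in U:q_1(x),q_2(x)\ge T\}\ge\beta.$$
Pass to a subsequence, and exchange the two charts if necessary. We obtain $T_n\to\infty$ such that
$$E_n=\{x\in O_n\cap U:T_n\le q_2(x)\le q_1(x)\}\qquad\text{satisfies}\qquad\nu_{O_n}(E_n)\ge\beta/3.$$

\step{2}{One progression contains many of these points.}
The map $g_{1,n}$ permutes the points of $O_n$ in each gap annulus of $\Phi_{1,n}$. So the function
$$x\mapsto\frac1{q_1(x)}\#\{0\le i<q_1(x):g_{1,n}^ix\in E_n\},$$
extended by zero outside these annuli, has mean $\nu_{O_n}(E_n)$. Choose $x=\Phi_{1,n}(\theta_0,r_0)$ at which it is at least $\beta/3$. Put $q=q_1(x)$, so that $q\ge T_n$. Consider
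$$F(t)=\rho_{2}\big(\Phi_{1,n}(\theta_0+t,r_0)\big),$$
where $\rho_2$ is the coordinate of $\Phi_{2,n}$ and $t$ ranges over the interval on which $(\theta_0+t,r_0)\in R_1$. The function $F$ is bounded in $C^5$. Both $|F'|$ and $|4(F''')^2-3F''F''''|$ are bounded away from zero. All these bounds are uniform in $n$.

As $i$ runs from $0$ to $q-1$, the number $ip/q$ runs through all multiples of $1/q$ modulo $1$. Apply Lemma \ref{progression} to the first chart and Lemma \ref{gap} to the second. We find at least $\beta q/3$ integers $j$ for which there is a fraction $a_j/b_j\in J$ with
\begin{equation}\label{approx}
T_n\le b_j\le q,\qquad|F(j/q)-a_j/b_j|\le b_j^{-\tau}+Cq^{1-\tau}.
\end{equation}

\step{3}{Few of the $b_j$ are small.}
Since $|F'|$ is bounded below, a given fraction with denominator $b$ satisfies \eqref{approx} for at most $C(qb^{-\tau}+1)$ values of $j$. So the number of $j$ with $b_j\le q^{1/3}$ is at most
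$$C\sum_{T_n\le b\le q^{1/3}}b\,(qb^{-\tau}+1)\le C\big(qT_n^{2-\tau}+q^{2/3}\big)=o(q).$$
For large $n$, at least $\beta q/4$ integers $j$ remain. For these, the error in \eqref{approx} is at most $Cq^{-12}$. They all lie in an interval of length $q$, so five of them lie in an interval whose length depends only on $\beta$. Since $q\to\infty$, this contradicts Lemma \ref{det}.
\end{proof}

\section{The invariant connection}\label{conn}

A connection on $TM$ is \emph{symplectic} if it is torsion free and $\omega$ is parallel. Symplectic connections are the sections of an affine bundle modeled on $S^3T^*M$, so it makes sense to speak of measurable ones.

\begin{proposition}\label{connection}
Assume $(*)$. Then $\G$ preserves a measurable symplectic connection.
\end{proposition}

\subsection{Structures of first order}

We first show that $\G$ preserves no structure on the tangent planes other than $\omega$.

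\begin{lemma}\label{firstorder}
Suppose that some $g\in\G$ has a KAM chart. Then $\G$ preserves no measurable field of lines, of pairs of lines, or of conformal structures.
\end{lemma}

\begin{proof}
A pair of distinct lines or a conformal structure determines, up to sign, a quadratic form of determinant $\pm1$. The square of this form would be a nonzero invariant section of $S^4T^*M$. Proposition \ref{regularity} excludes this. Suppose now that $\mathcal L$ is an invariant line field.

\step{1}{$\mathcal L=\R X$ almost everywhere on $K$.}
Almost every $r\in D$ is not isolated in $D$. On the corresponding circles, the derivative of $g$ in the chart is $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$. On the $g$-invariant subset of $K$ where $\mathcal L\ne\R X$, write $\mathcal L=\R(uX+\partial_r)$. Then $u\circ g=u+1$. By Poincar\'e recurrence, this subset is null.

\step{2}{Circles that return to $K$ have bounded length.}
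Let $\g\in\G$, and put $F_r(\theta)=\rho(\g\Phi(\theta,r))$. It is defined on the open set of $\theta$ for which $\g\Phi(\theta,r)\in A$. By Step 1 and Fubini's theorem, for almost every $r\in D$ we have $F_r'=0$ almost everywhere on $F_r^{-1}(D)$. By the area formula, the image of $F_r$ then meets $D$ in a null set.

Suppose that $F_r(\theta_0)$ is a density point of $D$. Take the component of the domain that contains $\theta_0$. Its image is an interval that contains a density point of $D$ and meets $D$ in a null set, so it is a single point. The level sets of $\rho$ are compact subsets of $A$, so the component is all of $\T$. Thus $\g$ maps the circle $\Phi(\T\times\{r\})$ into a circle of the chart.

Let $Y_x$ denote the circle of the chart through $x$, and let $L$ be the maximal length of these circles. We have shown that $\g Y_x$ has length at most $L$ for almost every $x\in K\cap\g^{-1}K$.

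\step{3}{Contradiction.}
By Jensen's inequality and Lemma \ref{moment},
$$\E\,\mathrm{length}(w_nY_x)^{-\delta}\le\int_{\T}\E|Dw_n(X)|^{-\delta}\,d\theta\le Ce^{-cn}.$$
With Step 2 and Markov's inequality, this gives $\E\,m(K\cap w_n^{-1}K)\le Ce^{-cn}$. But by the mean ergodic theorem, the Ces\`aro averages of the left side converge to $m(K)^2>0$.
\end{proof}

\subsection{Reduction of the jet bundle}

Let $G$ be the group of $4$-jets at $0$ of area-preserving germs of $(\R^2,0)$. It is a connected real algebraic group. Let $S^d$ be the space of homogeneous polynomials of degree $d$ on $\R^2$. The Lie algebra of $G$ is $S^2\oplus S^3\oplus S^4\oplus S^5$ with the truncated Poisson bracket. Thus $G=\SL(2,\R)\ltimes U$, where $U$ is unipotent with Lie algebra $\mathfrak u=S^3\oplus S^4\oplus S^5$.

Each $S^d$ is irreducible under $\SL(2,\R)$, and the brackets $\{x^3,y^3\}$ and $\{x^3,y^4\}$ are nonzero. Hence $[\mathfrak u,\mathfrak u]=S^4\oplus S^5$. So the group of $2$-jets is
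$$G_2=G/[U,U]=\SL(2,\R)\ltimes S^3.$$
The group $\G$ acts on the principal $G$-bundle $\mathcal P\to M$ of $4$-jets of area-preserving charts.

\begin{proof}[Proof of Proposition \ref{connection}]
\step{1}{An invariant reduction.}
Let $Z$ be the vector space of pairs consisting of the $3$-jet of a vector field and the $4$-jet of a function modulo constants, both at $0\in\R^2$. The group $G$ acts linearly on $Z$. The formula for $\mathcal C$ defines a $G$-invariant polynomial on $Z\times Z$, of degree at most $9$ in each variable. Put
$$V=\bigoplus_{j\le9}\mathrm{Sym}^jZ,\qquad\iota(z)=(1,z,\dots,z^9).$$
Then $\mathcal C(z,z')=B(\iota z,\iota z')$ for a $G$-invariant bilinear form $B$ on $V$. Write $Z_x$ and $V_x$ for the fibers of the bundles associated with $\mathcal P$.

For $x\in\g K$, let $z_\g(x)\in Z_x$ be the jet at $x$ of the pair $(X,\rho)$ of the chart $\g\Phi$. Define
$$\mathcal V(x)=\operatorname{span}\{\iota z_\g(x):\g\in\G,\ x\in\g K\}\subset V_x.$$
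This is a measurable $\G$-invariant field of subspaces. It is nonzero almost everywhere, by ergodicity. By Proposition \ref{identity}, $B$ vanishes on $\mathcal V(x)\times\mathcal V(x)$ for almost every $x$.

The orbits of $G$ on the Grassmannians of $V$ are locally closed, and $m$ is ergodic. By the cocycle reduction lemma \cite[Lem.~5.2.11]{Zi}, there is therefore a subspace $\mathcal V_0\subset V$ such that almost every $\mathcal V(x)$ is the image of $\mathcal V_0$ under some element of $\mathcal P_x$. These elements form a measurable $\G$-invariant reduction of $\mathcal P$ to the real algebraic group $H=\mathrm{Stab}_G(\mathcal V_0)$.

\step{2}{$H\ne G$.}
The space $\mathcal V_0$ contains $\iota z$ for some $z=(X,\rho)$ with $X(0)\ne0$ and $d\rho(0)\ne0$. If $H=G$, then $\mathcal C(z,hz)=0$ for all $h\in G$. Since $G$ is connected, one of the three factors of $\mathcal C(z,hz)$ then vanishes identically in $h$.

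The group $G$ acts transitively on the $4$-jets of immersed parametrized curves through $0$. Indeed, a curve $(c_1(t),c_2(t))$ with $c_1'\ne0$ is the image of the horizontal axis under the area-preserving germ
$$(t,s)\mapsto\big(c_1(t),\,c_2(t)+s/c_1'(t)\big),$$
and any immersed curve has this form after a rotation. So, as $h$ varies, the first four derivatives of $\rho\circ h^{-1}$ along the integral curve of $X$ take all values for which the first derivative is nonzero. Hence neither of the first two factors vanishes identically. By invariance, the third factor is the second one with $h$ replaced by $h^{-1}$. This is a contradiction.

\step{3}{$H$ fixes a connection.}
The image of $H$ in $\SL(2,\R)$ is closed and has finitely many components. A proper subgroup of this kind preserves a line, a pair of lines, or a conformal structure. By Lemma \ref{firstorder}, the image is therefore all of $\SL(2,\R)$.

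It follows that the image of $H\cap U$ in $U/[U,U]=S^3$ is an $\SL(2,\R)$-invariant subspace. If it is $S^3$, then $H\cap U=U$ because $U$ is nilpotent, and so $H=G$. By Step 2, it must be zero. Consequently the image $H_2$ of $H$ in $G_2$ projects isomorphically onto $\SL(2,\R)$.

Consider the action of $H_2$ on the affine space $G_2/\SL(2,\R)\cong S^3$. The element of $H_2$ above $-I$ is central in $H_2$ and has linear part $-1$. It has a unique fixed point, which is then fixed by all of $H_2$. Hence the bundle associated with $G_2/\SL(2,\R)$ has a measurable $\G$-invariant section. This is the bundle of symplectic connections: the $2$-jet of a chart at $x$ corresponds to the connection whose Christoffel symbols in that chart vanish at $x$.
\end{proof}

\section{Affine structure and finite orbits}\label{affine}

\subsection{From the connection to the torus}

\begin{proposition}\label{torus}
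Assume $(*)$. Then a $C^\infty$ diffeomorphism $M\to\T^2$ conjugates $\G$ to a subgroup of $\SL(2,\Z)\ltimes\T^2$, and this subgroup contains an element with hyperbolic linear part.
\end{proposition}

\begin{proof}
Let $\nabla$ be the connection given by Proposition \ref{connection}.

\step{1}{$\nabla$ is Lipschitz and flat.}
Write $\nabla=\nabla^0+\sigma$, where $\nabla^0$ is the Levi-Civita connection and $\sigma$ is a section of $S^3T^*M$. Invariance of $\nabla$ is the equation of Proposition \ref{regularity}, with $c_\g$ given by $\g_*\nabla^0-\nabla^0$. So $\nabla$ is Lipschitz.

Its curvature is then defined almost everywhere. It is the product of $\omega$ with an invariant measurable section of $\mathfrak{sl}(TM)\cong S^2T^*M$. By Proposition \ref{regularity}, it vanishes.

\step{2}{$\nabla$ defines an affine structure.}
Mollify the Christoffel symbols in a local chart. The curvature is linear in their derivatives and quadratic in the symbols themselves, which are continuous. So the curvature of the mollified connections tends to zero locally uniformly. Hence parallel transport for $\nabla$ is locally independent of the path.

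We obtain local parallel coframes of class $C^1$. They are closed, because $\nabla$ is torsion free. Their primitives form an atlas of $C^2$ charts with affine transition maps, and $\G$ acts affinely in these charts. By Benz\'ecri's theorem \cite{Be}, a closed surface with an affine structure has Euler characteristic zero. So $M$ is a torus.

\step{3}{The structure is the standard one.}
The linear holonomy groups $\mathrm{Hol}_x\subset\SL(T_xM)$ are now abelian, and $D_x\g$ conjugates $\mathrm{Hol}_x$ to $\mathrm{Hol}_{\g x}$. Commuting nonscalar $2\times2$ matrices have the same complex eigenlines. If $\mathrm{Hol}_x\not\subset\{\pm I\}$, these eigenlines define an invariant field of lines, of pairs of lines, or of conformal structures. This contradicts Lemma \ref{firstorder}.

So $\nabla$ has a parallel Riemannian metric, and $M$ is a flat torus. We obtain a $C^2$ diffeomorphism $h:M\to\T^2$ with $h\G h^{-1}\subset\SL(2,\Z)\ltimes\T^2$.

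\step{4}{$h$ is smooth.}
A subgroup of $\SL(2,\Z)$ without hyperbolic elements is finite or fixes a line. By Lemma \ref{firstorder}, some $\g\in\G$ therefore has hyperbolic linear part, and so $\g$ is Anosov. A $C^1$ conjugacy between two $C^\infty$ Anosov diffeomorphisms of the $2$-torus is $C^\infty$ \cite{Ll}. Hence $h$ is $C^\infty$.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem A]
In case (b), the translation parts of the generators have a common denominator $q$. Then $\G$ preserves the finite set $\frac1{qn}\Z^2/\Z^2$ for every $n$, so (a) fails.

Conversely, suppose that $\G$ has infinitely many finite orbits. By Proposition \ref{equidist}(a), their sizes are unbounded. A power of the twisting element has a KAM chart, so $(*)$ holds with $\f_n=\f$. By Proposition \ref{torus}, we may assume that $\G$ is a group of affine maps of $\T^2$.

Put the origin at a point of a finite orbit $O$. A power of an element with hyperbolic linear part fixes $O$ pointwise. This power is a linear hyperbolic automorphism, so its fixed points are rational. Thus $O$ consists of rational points. The translation part of each $\g\in\G$ is $\g(0)\in O$, and (b) follows.
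\end{proof}

\begin{proof}[Proof of Theorem B]
Suppose that the statement fails at $\f\in\mathcal E$. By Proposition \ref{equidist}(a), there are tuples $\f_n\to\f$ with finite orbits $O_n$ such that $|O_n|\to\infty$. By Theorem \ref{KAM}, hypothesis $(*)$ holds along a subsequence. So $\G$ is smoothly conjugate to a group of affine maps. An affine map is linear in a chart around each of its fixed points, so all its Birkhoff invariants vanish. Hence no element of $\G$ is of type (T1), a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem C]
The first assertion is local. By Theorem B, we may work in an open set $\mathcal N\subset\mathcal E$ on which every finite orbit has at most $s$ points. A Hausdorff limit of invariant sets with at most $s$ points is again such a set. So the tuples with a finite orbit form a closed subset of $\mathcal N$.

This subset has empty interior. Indeed, by the conservative Kupka--Smale theorem \cite{Ro}, a small perturbation makes the sets $P_i=\operatorname{Fix}(f_i^{s!})$ finite for $i=1,2$. Choose $h\in\Diff$ close to the identity with $h(P_2)\cap P_1=\emptyset$, and replace $f_2$ by $hf_2h^{-1}$. A finite orbit of the new tuple would lie in $P_1\cap h(P_2)$, which is empty.

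If there is no finite orbit, then $m$ is the only stationary measure, by Theorem \ref{rigidity}. For any $x\in M$, every limit point of $\frac1n\sum_{j<n}\mu^{*j}*\delta_x$ is stationary. So these measures converge to $m$, and the orbit of $x$ is dense.
\end{proof}

\begin{thebibliography}{BFMS}
\bibitem[BFMS]{BFMS} U.~Bader, D.~Fisher, N.~Miller and M.~Stover, \emph{Arithmeticity, superrigidity, and totally geodesic submanifolds}, Ann. of Math. 193 (2021).
\bibitem[BZ]{BZ} T.~B\'enard and Z.~Zhang, \emph{Rigidity and equidistribution of random walks by diffeomorphisms near the conservative regime}, arXiv:2605.27008.
\bibitem[BL]{BL} Y.~Benoist and F.~Labourie, \emph{Sur les diff\'eomorphismes d'Anosov affines \`a feuilletages stable et instable diff\'erentiables}, Invent. Math. 111 (1993).
\bibitem[Be]{Be} J.-P.~Benz\'ecri, \emph{Sur les vari\'et\'es localement affines et localement projectives}, Bull. Soc. Math. France 88 (1960).
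\bibitem[BP]{BP} E.~Bombieri and J.~Pila, \emph{The number of integral points on arcs and ovals}, Duke Math. J. 59 (1989).
\bibitem[BR]{BR} A.~Brown and F.~Rodriguez Hertz, \emph{Measure rigidity for random dynamics on surfaces and related skew products}, J. Amer. Math. Soc. 30 (2017).
\bibitem[CD]{CD} S.~Cantat and R.~Dujardin, \emph{Finite orbits for large groups of automorphisms of projective surfaces}, arXiv:2012.01762.
\bibitem[Ch]{Ch} P.~N.~Chung, \emph{Stationary measures and orbit closures of uniformly expanding random dynamical systems on surfaces}, arXiv:2006.03166.
\bibitem[CTZ]{CTZ} P.~Corvaja, J.~Tsimerman and U.~Zannier, \emph{Finite orbits in surfaces with a double elliptic fibration and torsion values of sections}, arXiv:2302.00859.
\bibitem[ES]{ES} R.~Elliott Smith, \emph{Uniformly expanding random walks on manifolds}, Nonlinearity 36 (2023).
\bibitem[EFW]{EFW} A.~Eskin, S.~Filip and A.~Wright, \emph{The algebraic hull of the Kontsevich--Zorich cocycle}, Ann. of Math. 188 (2018).
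\bibitem[Fi]{Fi} S.~Filip, \emph{Measure rigidity beyond homogeneous dynamics}, arXiv:2512.13865.
\bibitem[FFL]{FFL} S.~Filip, D.~Fisher and B.~Lowe, \emph{Finiteness of totally geodesic hypersurfaces}, preprint (2024).
\bibitem[La]{La} V.~F.~Lazutkin, \emph{KAM Theory and Semiclassical Approximations to Eigenfunctions}, Springer, 1993.
\bibitem[Ll]{Ll} R.~de la Llave, \emph{Smooth conjugacy and S-R-B measures for uniformly and non-uniformly hyperbolic systems}, Comm. Math. Phys. 150 (1992).
\bibitem[P\"o]{Pos} J.~P\"oschel, \emph{Integrability of Hamiltonian systems on Cantor sets}, Comm. Pure Appl. Math. 35 (1982).
\bibitem[Po]{Po} R.~Potrie, \emph{A remark on uniform expansion}, Rev. Un. Mat. Argentina 64 (2022).
\bibitem[Ro]{Ro} R.~C.~Robinson, \emph{Generic properties of conservative systems}, Amer. J. Math. 92 (1970).
\bibitem[Sh]{Sh} Z.~Shang, \emph{A note on the KAM theorem for symplectic mappings}, J. Dynam. Differential Equations 12 (2000).
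\bibitem[Zi]{Zi} R.~J.~Zimmer, \emph{Ergodic Theory and Semisimple Groups}, Birkh\"auser, 1984.
\end{thebibliography}

\end{document}
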